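\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The $L_1$ compression exponent of the Grigorchuk group is $\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L_1$ compression exponent of the first Grigorchuk group $\G$ equals $\frac12$, and that the same holds in $L_p$ for every $p\in[1,2]$. The upper bound comes from an isoperimetric-type inequality. Let $\G=\langle a,b,c,d\rangle$ act by measure-preserving transformations, and let $\sigma$ be the Lysenok substitution. The element $\sigma^J(a)$ has word length of order $2^J$, yet we prove that translating any measurable set by it changes that set by at most $2^{J/2+o(J)}$ times its perimeter. To prove this we first regularize the set, at a cost polynomial in the scale. Commuting elements with disjoint supports then attach independent random signs to the terms of the triangle inequality, and self-similarity absorbs the cost of the regularization.
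\end{abstract}

\maketitle

\section{Introduction}

Fix $p\in[1,\infty)$ and a finitely generated group $G$ with word metric $d_W$. The \emph{$L_p$ compression exponent} $\alpha_p(G)$, introduced for $p=2$ in~\cite{GK}, is the supremum of those $\alpha\ge 0$ for which there exist a Lipschitz mapping $F:G\to L_p$ and $\delta>0$ such that
\[
\forall\, x,y\in G,\qquad \|F(x)-F(y)\|_p\ge \delta\, d_W(x,y)^\alpha .
\]
If $p\in[1,2]$, then $L_2$ is isometric to a subspace of $L_p$, and $L_p$ is isometric to a subspace of $L_1$ (see~\cite{BL}). Therefore
\begin{equation}\label{eq:monotone}
\alpha_2(G)\le\alpha_p(G)\le\alpha_1(G).
\end{equation}
In this range, an upper bound is thus strongest when $p=1$. It can also be out of reach of methods that work for $p=2$. For example, Thompson's group $F$ has $\alpha_2=\frac12$, while its word metric is equivalent to an $\ell_1$ metric~\cite{AGS}.

We study these exponents for the first Grigorchuk group $\G$, the original example of a group of intermediate growth~\cite{Gri80,Gri84}. Tessera~\cite{Tes} deduced from its growth rate that $\alpha_2(\G)\ge 0.19$; see also~\cite{Gou}. Lower bounds on the speed of random walks give upper bounds on $\alpha_p$ for amenable groups~\cite{ANP,NP08,NP11}, but these are vacuous at $p=1$. We are not aware of a published upper bound on $\alpha_1(\G)$ other than the trivial bound $1$. Here we compute its value.

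\begin{thm}\label{thm:main}
We have $\alpha_1(\G)=\frac12$. Moreover, $\alpha_p(\G)=\frac12$ for every $p\in[1,2]$.
\end{thm}

\subsection{The group}\label{sec:group}
Automorphisms of the rooted binary tree $\{0,1\}^*$ will act on the right. The \emph{section} $g_v$ of an automorphism $g$ at a vertex $v$ is defined by $(vw)g=(vg)(wg_v)$, so that $(gh)_v=g_vh_{vg}$. We write $g=(g_0,g_1)$ when $g$ fixes the vertices $0$ and $1$. The group $\G$ is generated by the set of involutions $S=\{a,b,c,d\}$, where $a$ changes the first letter of every nonempty word and
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
The sets $A=\{1,a\}$ and $B=\{1,b,c,d\}$ are subgroups. Let $|g|$ denote word length with respect to $S$, and put $d_W(x,y)=|x^{-1}y|$.

We use the following known facts. For the first three see~\cite[Chapter~VIII]{Har}; the substitution in (F2) is due to Lysenok~\cite{Lys}. The fourth follows from~\cite{Bar}.\footnote{Throughout, $C$ denotes a positive universal constant whose value may change from line to line, and $P\lesssim Q$ means $P\le CQ$.}

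\begin{enumerate}
\item[(F1)] Sections of elements of $\G$ belong to $\G$, and $|g_v|\le(|g|+1)/2$ for $v\in\{0,1\}$. By iteration, $|g_v|-1\le 2^{-j}(|g|-1)$ for $v\in\{0,1\}^j$.
\item[(F2)] The substitution $a\mapsto aca$, $b\mapsto d$, $c\mapsto b$, $d\mapsto c$ defines an endomorphism $\sigma$ of $\G$. It satisfies $\sigma(g)=(\vartheta(g),g)$, where $\vartheta$ is the homomorphism with $\vartheta(a)=d$, $\vartheta(b)=1$ and $\vartheta(c)=\vartheta(d)=a$.
\item[(F3)] The normal closure $K$ of $(ab)^2$ has index $16$, and $(k,k')\in K$ for all $k,k'\in K$.
\item[(F4)] For $r\ge1$, at most $\exp(Cr^{4/5})$ elements of $\G$ have length at most $r$. In particular, $\G$ is amenable.
\end{enumerate}

Say that $g$ is \emph{supported below} $v$ if it fixes every vertex that does not have $v$ as a prefix. In that case $q^{-1}gq$ is supported below $vq$. Elements that are supported below different vertices of the same level commute.

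By (F2), $\sigma^j(g)$ fixes $1^j$ and has section $g$ there. Since $\vartheta((ab)^2)=1$, we have $\sigma(k)=(1,k)\in K$ for $k\in K$. Hence $\sigma^j(K)$ is supported below $1^j$. Finally,
\begin{equation}\label{eq:length}
2^J\le|\sigma^J(a)|\le 2^{J+1}-1.
\end{equation}
The upper bound is the length of the substituted word. For the lower bound, $\sigma^J(ab)$ has the section $ab$, of length $2$, at level $J$. So $|\sigma^J(ab)|\ge 2^J+1$ by (F1), and $\sigma^J(b)\in S$.

\subsection{Compression functions}
By~\eqref{eq:monotone}, Theorem~\ref{thm:main} is contained in the following more precise statement.

\begin{thm}\label{thm:precise}\leavevmode
\begin{enumerate}
\item[(i)] Suppose that $\omega:[1,\infty)\to[0,\infty)$ is nondecreasing and that $F:\G\to L_1$ satisfies
$\omega(d_W(x,y))\le\|F(x)-F(y)\|_1\le d_W(x,y)$ for all distinct $x,y\in\G$. Then
\[
\forall\, t\ge16,\qquad \omega(t)\lesssim\sqrt t\,e^{C(\log\log t)^2}.
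\]
\item[(ii)] There exists $F:\G\to\ell_2$ such that all distinct $x,y\in\G$ satisfy
\[
\frac{\sqrt{d_W(x,y)}}{\log(2d_W(x,y))}\lesssim\|F(x)-F(y)\|_2\le d_W(x,y).
\]
\end{enumerate}
\end{thm}

Part (i) is our main contribution. Part (ii) is elementary and is proved in Section~\ref{sec:embedding}. The obstruction behind (i) is already present in finite quotients. Recall that the $L_1$ distortion of a finite metric space is the least $D$ for which it admits a $1$-Lipschitz mapping into $L_1$ that shrinks no distance by a factor larger than $D$.

\begin{cor}\label{cor:finite}
For $J\ge2$, let $\G_J$ be the group of permutations that $\G$ induces on $\{0,1\}^{J+2}$, with the word metric given by $S$. The $L_1$ distortion of $\G_J$ is at least $2^{J/2}e^{-C(\log J)^2}$.
\end{cor}

\subsection{Deep-versus-shallow isoperimetry}
Let $\G$ act on the right on a $\sigma$-finite measure space $(X,\nu)$ by measure-preserving bijections. For $f:X\to\R$ and $g\in\G$ write
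\[
D_gf(x)\eqdef f(xg)-f(x).
\]

\begin{defn}
For a measurable set $\Omega\subseteq X$, possibly of infinite measure, put
\[
|\partial_g\Omega|\eqdef\|D_g\1_\Omega\|_1=\nu(\Omega\triangle\Omega g)\qquad\text{and}\qquad|\partial\Omega|\eqdef\sum_{s\in S}|\partial_s\Omega|.
\]
We call $|\partial\Omega|$ the \emph{perimeter} of $\Omega$.
\end{defn}

The triangle inequality gives $|\partial_g\Omega|\le|g|\cdot|\partial\Omega|$. For the elements $\sigma^J(a)$, which reproduce the generator $a$ at depth $J$ in the tree, the factor $|g|$ can be replaced by roughly its square root.

\begin{thm}\label{thm:iso}
For every such action, every measurable $\Omega\subseteq X$ and every $J\ge2$,
\[
|\partial_{\sigma^J(a)}\Omega|\le 2^{J/2}e^{C(\log J)^2}|\partial\Omega|.
\]
\end{thm}

Since $|D_gf|=\int_\R|D_g\1_{\{f>r\}}|\ud r$, an inequality of this form holds for all measurable sets if and only if it holds, with the same constant, for all measurable functions. Thus Theorem~\ref{thm:iso} says that
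\begin{equation}\label{eq:functional}
\|D_{\sigma^J(a)}f\|_1\le 2^{J/2}e^{C(\log J)^2}\sum_{s\in S}\|D_sf\|_1 .
\end{equation}

\subsection{From isoperimetry to non-embeddability}
The averaging argument below is standard; compare~\cite{NP11,CSV}.

\begin{proof}[Proof of Theorem~\ref{thm:precise}(i)]
Let $X$ be the set of nonempty proper subsets of $\G$, with the product topology. It is locally compact and second countable, and $\G$ acts on it by $W\cdot g=g^{-1}W$. The sets
\[
X_{x,y}\eqdef\{W\in X:\ \1_W(x)\neq\1_W(y)\}
\]
are compact and open, and they cover $X$.

Push the product of the measure underlying $L_1$ and Lebesgue measure forward by the map $(\zeta,r)\mapsto\{x\in\G: F(x)(\zeta)>r\}$, and restrict the result to $X$. This gives a Radon measure $\nu_1$ with $\nu_1(X_{x,y})=\|F(x)-F(y)\|_1$. For $q\in\G$ let $\nu_q$ be the image of $\nu_1$ under $W\mapsto W\cdot q$. Then
\[
\nu_q(X_{x,y})=\|F(qx)-F(qy)\|_1\le d_W(x,y),
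\]
so the measures $\nu_q$ are uniformly bounded on compact sets. The image of $\nu_q$ under $g$ is $\nu_{qg}$. Average $\nu_q$ over the sets of a right F\o lner sequence and pass to a vaguely convergent subsequence. The limit $\nu$ is an invariant Radon measure.

Take $\Omega=\{W\in X:1\in W\}$. Then $|\partial_g\Omega|=\nu(X_{1,g})$ is a limit of averages of the numbers $\|F(q)-F(qg)\|_1$. Hence $\omega(|g|)\le|\partial_g\Omega|\le|g|$ for $g\ne1$, and in particular $|\partial\Omega|\le4$. Theorem~\ref{thm:iso} and~\eqref{eq:length} yield $\omega(2^J)\le 4\cdot2^{J/2}e^{C(\log J)^2}$. It remains to take $J=\lceil\log_2t\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $F:\G_J\to L_1$ be $1$-Lipschitz. Apply~\eqref{eq:functional} on $X=\G_J$, with counting measure, to each function $x\mapsto F(x)(\zeta)$, and integrate over $\zeta$. We find $x\in\G_J$ with
\[
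\|F(x\sigma^J(a))-F(x)\|_1\le4\cdot2^{J/2}e^{C(\log J)^2}.
\]
It remains to check that the lower bound in~\eqref{eq:length} persists in $\G_J$. The element $(ab)^2=(ca,ac)$ acts nontrivially on $\{0,1\}^2$, so $ab$ does not act there like any element of $S\cup\{1\}$. Hence, if $g\in\G$ has the same image in $\G_J$ as $\sigma^J(ab)$, then $|g_{1^J}|\ge2$, and $|g|\ge 2^J+1$ by (F1).
\end{proof}

\subsection{Overview of the proof of Theorem~\ref{thm:iso}}
Fix a level $j$ and put $n=2^j$ and $\tau=\sigma^j(a)$. Write $|\partial_\tau\Omega|$ as the integral of $D_\tau\1_\Omega$ against a bounded test function, and expand $\tau$ into its $2n-1$ letters. This expresses $|\partial_\tau\Omega|$ as an integral, over the boundary of $\Omega$, of a sum of about $n$ bounded terms.

As the letters are read, the vertex $1^j$ travels through all of level $j$. The terms of the sum are therefore attached to different subtrees. Suppose that the test function is almost invariant under the subgroup $H$ that acts trivially below $1^j$. Then the sign of each term can be changed by an element that is supported near its subtree, with almost no effect on distant terms. The sum thus has subgaussian tails at scale $\sqrt n$.

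This does not yet suffice, because the boundary of $\Omega$ could lie inside the rare set where the sum is large. To exclude this, we average $\1_\Omega$ over $H$ and then apply a function that is constant near $0$ and near $1$. The test function for the resulting regularization has $L_1$ norm at most $n^{O(1)}|\partial\Omega|$. Hence the total mass of the sum above the level $C\sqrt{n\log n}$ is $O(|\partial\Omega|)$, wherever the boundary lies.

The regularization itself costs $n^{O(1)}|\partial\Omega|$, which is far more than $\sqrt n\,|\partial\Omega|$. However, this error is additive, and we can afford it when $j$ is a small multiple of $J$. We then repeat the argument for the action of $\sigma^j(\G)$.

Applying a nonlinear function to an averaged cut is the device behind the recent proofs that $L_1$ has sharp metric cotype $2$~\cite{CWX} and that $\ell_1$ has metric Markov cotype $2$~\cite{OAI}. Section~\ref{sec:history} describes further related work.

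\section{Proof of Theorem~\ref{thm:iso}}

\subsection{Two facts about the action on the tree}
Let $w_j$ be the word obtained by applying the substitution $j$ times to $a$. Then $w_0=a$ and $w_j=w_{j-1}\sigma^{j-1}(c)w_{j-1}$. Hence $w_j$ is a palindrome of length $2^{j+1}-1$.

\begin{lem}\label{lem:path}
Write $w_j=s_1\cdots s_m$, where $m=2^{j+1}-1$, and put $p_t=s_1\cdots s_t$, with $p_0=1$. The vertices $1^{j+1}p_t$, for $0\le t\le m$, are pairwise distinct. They therefore exhaust level $j+1$.
\end{lem}

\begin{proof}
The case $j=0$ is clear, so let $j\ge1$. For $0\le t\le 2^j-1$ the word $p_t$ is a prefix of $w_{j-1}$. By induction, the corresponding vertices $1^{j+1}p_t$ have pairwise distinct parents. Since $w_j$ is a palindrome in involutions, $p_{m-t}=\sigma^j(a)p_t$. Hence $1^{j+1}p_{m-t}=(1^j0)p_t$, which is the sibling of $1^{j+1}p_t$.
\end{proof}

\begin{lem}\label{lem:kappa}
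There is an element $\varkappa\in K$ that fixes $111$ and has section $a$ there.
\end{lem}

\begin{proof}
Put $\varrho=(ab)^2=(ca,ac)$ and note that $(ac)^2=(da,ad)$. Both $\varrho^2$ and $\sigma(\varrho)=(1,\varrho)$ lie in $K$ and fix $11$. Their sections at $11$ are $ad$ and $ac$, respectively. So $\sigma(\varrho)^{-1}\varrho^2\in K$ fixes $11$ with section $cd=b$. Its conjugate by $\sigma^2(a)$ lies in $K$ and fixes $11$ with section $aba=(c,a)$.
\end{proof}

\subsection{The estimate at one scale}

\begin{prop}\label{prop:step}
Let $j\ge3$ and $n=2^j$. For every measurable $\Omega\subseteq X$ with $|\partial\Omega|<\infty$ there is a measurable function $\tilde f:X\to[0,1]$ such that
\begin{equation}\label{eq:step}
\|\tilde f-\1_\Omega\|_1\lesssim n^{15}|\partial\Omega|\qquad\text{and}\qquad\sum_{s\in S}\|D_{\sigma^j(s)}\tilde f\|_1\lesssim\sqrt{n\log n}\,|\partial\Omega|.
\end{equation}
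\end{prop}

The proof occupies the rest of this subsection. Write $f=\1_\Omega$, $\tau=\sigma^j(a)$ and $L=\sigma^j(\G)$.

\subsubsection{An averaging operator}
Define
\[
H\eqdef\{h\in\G:\ 1^jh=1^j\ \text{and}\ h_{1^j}=1\}.
\]
The group $L$ fixes $1^j$, so it normalizes $H$. Its subgroup $\sigma^j(K)$ is supported below $1^j$, so it commutes with $H$. For $h\in H$ put
\[
\|h\|_*\eqdef\max_{l\in L}|l^{-1}hl|.
\]
The $16$ cosets of $K$ have representatives of length at most $15$, and it suffices to take the maximum over their images under $\sigma^j$. Therefore
\[
|h|\le\|h\|_*\le|h|+60n.
\]
The function $\|\cdot\|_*$ is symmetric, subadditive, invariant under conjugation by $L$, and zero at the identity.

Set $R=Mn^3$, where $M\ge1$ is a universal constant that will be fixed after~\eqref{eq:conjugate}. Let $\mu$ be the probability measure on $H$ that is proportional to $\exp(-\|h\|_*/R)$. The normalizing sum is finite by (F4), and it is at least $1$. The measure $\mu$ is symmetric and invariant under conjugation by $L$. By subadditivity, all $h_0,h\in H$ with $\|h_0\|_*\le R$ satisfy
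\begin{equation}\label{eq:slow}
|\mu(h_0^{-1}h)-\mu(h)|\le\frac{2\|h_0\|_*}{R}\,\mu(h).
\end{equation}
With $C$ as in (F4), we have $Cr^{4/5}\le r/(2R)$ for $r\ge(2CR)^5$. Consequently,
\begin{equation}\label{eq:moment}
\sum_{h\in H}\mu(h)|h|\le(2CR)^5+\sum_{r=1}^\infty re^{-r/(2R)}\lesssim n^{15}.
\end{equation}

For a bounded measurable function $\phi$ on $X$ define
\[
P\phi(x)\eqdef\sum_{h\in H}\mu(h)\phi(xh).
\]
The operator $P$ does not increase the $L_1$ norm or the supremum norm, and it is symmetric because $\mu$ is. Conjugation invariance of $\mu$ gives
\[
P\phi(xl)=\sum_{h\in H}\mu(h)\phi(xhl)\qquad(l\in L).
\]
In other words, $P$ commutes with translation by elements of $L$.

\subsubsection{The regularization and its test function}
Let $\Phi(r)=\min\{1,\max\{0,3r-1\}\}$. This function is $3$-Lipschitz, equals $0$ on $[0,\frac13]$, and equals $1$ on $[\frac23,1]$. Define
\[
u\eqdef Pf\qquad\text{and}\qquad\tilde f\eqdef\Phi(u).
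\]
By~\eqref{eq:moment},
\begin{equation}\label{eq:close}
\|u-f\|_1\le\sum_{h\in H}\mu(h)|\partial_h\Omega|\lesssim n^{15}|\partial\Omega|.
\end{equation}
Since $\Phi(f)=f$, we have $|\tilde f-f|\le3|u-f|$, and the first assertion of~\eqref{eq:step} follows. If $s\in\{b,c,d\}$, then $\sigma^j(s)\in S\cap L$, so
\[
\|D_{\sigma^j(s)}\tilde f\|_1\le3\|PD_{\sigma^j(s)}f\|_1\le3|\partial\Omega|.
\]
It remains to estimate $\|D_\tau\tilde f\|_1$.

Put $\varphi=|D_\tau\tilde f|/D_\tau u$ at points where $D_\tau\tilde f\neq0$, and $\varphi=0$ elsewhere. Then $|\varphi|\le3$, and $\varphi(x\tau)=-\varphi(x)$ because $\tau^2=1$. If $f(x)=f(x\tau)$ and $|u-f|\le\frac13$ at both $x$ and $x\tau$, then $\tilde f=f$ at both points, so $\varphi(x)=0$. By Markov's inequality and~\eqref{eq:close},
\[
\nu(\varphi\neq0)\le|\partial_\tau\Omega|+6\|u-f\|_1\lesssim n^{15}|\partial\Omega|.
\]

Now let $\psi=P\varphi$. Then
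\begin{equation}\label{eq:dual}
\|D_\tau\tilde f\|_1=\int_X\varphi\,D_\tau u\ud\nu=\int_X\varphi\,PD_\tau f\ud\nu=\int_X\psi\,D_\tau f\ud\nu.
\end{equation}
The function $\psi$ inherits from $\varphi$ the properties
\begin{equation}\label{eq:psi}
|\psi|\le3,\qquad\|\psi\|_1\lesssim n^{15}|\partial\Omega|,\qquad\psi(x\tau)=-\psi(x).
\end{equation}
Also, $\psi(xh_0)=\sum_h\mu(h_0^{-1}h)\varphi(xh)$. So~\eqref{eq:slow} shows that for every $x\in X$ and every $h_0\in H$ with $\|h_0\|_*\le R$,
\begin{equation}\label{eq:almost}
|\psi(xh_0)-\psi(x)|\le\frac{6\|h_0\|_*}{R}.
\end{equation}

\subsubsection{Independent signs}
We use the notation of Lemma~\ref{lem:path}, so that $\tau=s_1\cdots s_m$ with $m=2n-1$. Put $\xi_t(x)=\psi(xp_t^{-1})$. Telescoping in~\eqref{eq:dual} and using the invariance of $\nu$, we get
\begin{equation}\label{eq:telescope}
\|D_\tau\tilde f\|_1=\sum_{t=0}^{m-1}\int_X\psi(x)\,D_{s_{t+1}}f(xp_t)\ud\nu(x)=\sum_{t=0}^{m-1}\int_X\xi_t\,D_{s_{t+1}}f\ud\nu.
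\end{equation}

Let $z=1^{j-3}$. The vertex $zp_t$ is the ancestor of $1^{j+1}p_t$ four levels up. By Lemma~\ref{lem:path}, the map $t\mapsto zp_t$ takes each value at most $16$ times. We can therefore partition $\{0,\ldots,m-1\}$ into at most $64$ classes, so that within each class the letter $s_{t+1}$ is constant and the vertices $zp_t$ are pairwise distinct. Fix such a class $T$, let $s$ be its letter, and note that $|T|\le n$. Put
\[
\theta\eqdef\sum_{t\in T}\xi_t.
\]
In view of~\eqref{eq:telescope}, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_X|\theta|\,|D_sf|\ud\nu\lesssim\sqrt{n\log n}\,|\partial\Omega|.
\end{equation}

Let $\kappa=\sigma^{j-3}(\varkappa)$, where $\varkappa$ is given by Lemma~\ref{lem:kappa}. This element is supported below $z$, and $|\kappa|\lesssim n$. Like $\tau$, it fixes $1^j$ with section $a$, so $\kappa\in\tau H$. For $t\in T$, the element $\kappa_t=p_t^{-1}\kappa p_t$ is supported below $zp_t$. Hence the elements $\kappa_t$ commute with one another. For $\e\in\{0,1\}^T$ define
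\[
k_\e\eqdef\prod_{t\in T}\kappa_t^{\e_t},\qquad\text{so that}\qquad|k_\e|\lesssim n^2.
\]

Fix $t\in T$. If $t'\in T\setminus\{t\}$, then $p_t\kappa_{t'}p_t^{-1}$ is supported below $zp_{t'}p_t^{-1}$. This vertex is on the same level as $z$ and differs from it, so $p_t\kappa_{t'}p_t^{-1}\in H$. It follows that
\begin{equation}\label{eq:conjugate}
p_tk_\e p_t^{-1}=\tau^{\e_t}h_{t,\e}\qquad\text{for some $h_{t,\e}\in H$ with $\|h_{t,\e}\|_*\lesssim n^2$.}
\end{equation}
The implicit constant here does not depend on $M$. We now fix $M$ so large that $6\|h_{t,\e}\|_*/R\le1/n$ always holds. Since $\xi_t(xk_\e)=\psi(xp_t^{-1}\tau^{\e_t}h_{t,\e})$, it follows from~\eqref{eq:psi} and~\eqref{eq:almost} that
\[
\big|\xi_t(xk_\e)-(-1)^{\e_t}\xi_t(x)\big|\le\frac1n.
\]
Summing over $t\in T$, we obtain for all $x$ and $\e$,
\begin{equation}\label{eq:rademacher}
|\theta(xk_\e)|\le1+\Big|\sum_{t\in T}(-1)^{\e_t}\xi_t(x)\Big|.
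\end{equation}

Let $\e$ be uniformly distributed on $\{0,1\}^T$, and put $\Lambda=17\sqrt{n\log n}$. Recall that $|\xi_t|\le3$ and $|T|\le n$. By Hoeffding's inequality, for each fixed $x$ the sum in~\eqref{eq:rademacher} exceeds $\Lambda$ in absolute value with probability at most $2e^{-\Lambda^2/(18n)}\le2n^{-16}$. Its absolute value is always at most $\sum_{t\in T}|\xi_t(x)|$. Hence, by the invariance of $\nu$ and~\eqref{eq:psi},
\begin{align*}
\int_X(|\theta|-\Lambda-1)_+\ud\nu
&=\int_X\E_\e\big[(|\theta(xk_\e)|-\Lambda-1)_+\big]\ud\nu(x)\\
&\le2n^{-16}\sum_{t\in T}\|\xi_t\|_1\le2n^{-15}\|\psi\|_1\lesssim|\partial\Omega|.
\end{align*}
Since $|D_sf|\le1$, we conclude that
\[
\int_X|\theta|\,|D_sf|\ud\nu\le(\Lambda+1)|\partial_s\Omega|+\int_X(|\theta|-\Lambda-1)_+\ud\nu\lesssim\sqrt{n\log n}\,|\partial\Omega|.
\]
This is~\eqref{eq:goal}, and Proposition~\ref{prop:step} is proved.\qed

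\subsection{Iteration}
For $J\ge0$ let $Q(J)$ be the least constant such that $|\partial_{\sigma^J(a)}\Omega|\le Q(J)|\partial\Omega|$ for all measure-preserving actions of $\G$ and all measurable sets $\Omega$ of finite perimeter. By~\eqref{eq:length}, $Q(J)\le2^{J+1}$. As noted before~\eqref{eq:functional}, the same constant works for functions.

Let $3\le j\le J$, and let $\tilde f$ be given by Proposition~\ref{prop:step}. The formula $(x,g)\mapsto x\sigma^j(g)$ defines another measure-preserving action of $\G$ on $X$. Applying the definition of $Q(J-j)$ to this action, we get
\begin{align*}
|\partial_{\sigma^J(a)}\Omega|&\le2\|\tilde f-\1_\Omega\|_1+\|D_{\sigma^j(\sigma^{J-j}(a))}\tilde f\|_1\\
&\le2\|\tilde f-\1_\Omega\|_1+Q(J-j)\sum_{s\in S}\|D_{\sigma^j(s)}\tilde f\|_1.
\end{align*}
By~\eqref{eq:step}, this means that
\[
Q(J)\lesssim2^{15j}+\sqrt j\,2^{j/2}Q(J-j).
\]
Write $\beta(J)=2^{-J/2}Q(J)$. For $J\ge90$ choose $j=\lfloor J/30\rfloor$. Then $j\ge3$ and $J-j\le\frac{59}{60}J$, and
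\[
\beta(J)\lesssim1+\sqrt J\,\beta(J-j).
\]
After $O(\log J)$ applications of this inequality the argument of $\beta$ drops below $90$, where $\beta$ is bounded. Hence $\beta(J)\le e^{C(\log J)^2}$ for all $J\ge2$, which proves Theorem~\ref{thm:iso}.\qed

\section{A matching embedding}\label{sec:embedding}

We now prove Theorem~\ref{thm:precise}(ii). For $g\in\G$ and $j\ge1$ put
\[
N_j(g)\eqdef\big|\{v\in\{0,1\}^j:\ |g_v|\ge2\}\big|.
\]
By (F1), $N_j(g)=0$ unless $2^j<|g|$. The next lemma is a form of Grigorchuk's argument for the lower bound on the growth of $\G$~\cite{Gri84}.

\begin{lem}\label{lem:word}
Every $g\in\G$ satisfies $|g|\lesssim1+\sum_{j=1}^\infty2^jN_j(g)$.
\end{lem}

\begin{proof}
Let $\gamma\in\G$ have sections $\gamma_0,\gamma_1$. Write $\gamma_i=k_ir_i$ with $k_i\in K$ and $|r_i|\le15$. Put
\[
k=(k_0,k_1)=a\sigma(k_0)a\,\sigma(k_1)\in\G.
\]
The sections of $k^{-1}\gamma$ are $r_0$ and $r_1$, so $k^{-1}\gamma$ belongs to a fixed finite subset of $\G$. A geodesic word does not contain two consecutive letters $a$, so $|\sigma(k_i)|\le2|k_i|+1$. Therefore there is a universal constant $C_0$ such that
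\begin{equation}\label{eq:recursion}
|\gamma|\le2|\gamma_0|+2|\gamma_1|+C_0.
\end{equation}

We may assume that $|g|\ge2$. By (F1), the vertices $v$ with $|g_v|\ge2$ form a finite subtree $\mathcal T$ that contains the root. Apply~\eqref{eq:recursion} at every vertex of $\mathcal T$. The sections at vertices outside $\mathcal T$ have length at most $1$, so we obtain
\[
|g|\le(C_0+4)\sum_{v\in\mathcal T}2^{\mathrm{level}(v)}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:level}
For each $j\ge1$ there is a mapping $F_j$ from $\G$ to a Hilbert space such that all $x,g\in\G$ satisfy
\[
2^jN_j(g)\le\|F_j(xg)-F_j(x)\|^2\le8|g|^2.
\]
\end{lem}

\begin{proof}
Put $n=2^j$ and consider the Schreier graph of $\G$ on $\{0,1\}^j$. Each of $b,c,d$ either fixes a vertex or changes the letter that follows its first $0$. Thus every vertex has at most two neighbors other than itself, and $1^j$ and $1^{j-1}0$ have only one. By Lemma~\ref{lem:path}, applied to $w_{j-1}$, the graph is a path from $1^j$ to $1^{j-1}0$, up to loops and multiple edges. So there is a function $\lambda:\{0,1\}^j\to[0,1]$ with
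\[
\lambda(1^j)=0,\qquad\lambda(1^{j-1}0)=1,\qquad|\lambda(vs)-\lambda(v)|\le\frac2n\quad(s\in S).
\]
The section of a generator at a vertex of level $j$ is trivial, with two exceptions. The generators $b,c,d$ fix $1^j$ and have sections in $B$ there. They also fix $1^{j-1}0$ and have sections in $A$ there.

For $v\in\{0,1\}^j$ and $\gamma\in\G$ define
\[
\eta(v,\gamma)\eqdef\lambda(v)\delta_{\gamma A}+(1-\lambda(v))\delta_{\gamma B}\in\ell_2(\G/A\sqcup\G/B),
\]
and let
\[
F_j(x)\eqdef\sqrt n\,\big(\eta(vx,x_v)\big)_{v\in\{0,1\}^j}.
\]

For $s\in S$, the vector $\eta(vs,\gamma s_v)$ equals $\eta(v,\gamma)$ in the two exceptional cases. In all other cases the two vectors are at distance at most $2\sqrt2/n$. Summing over the $n$ coordinates gives $\|F_j(xs)-F_j(x)\|^2\le8$, which proves the upper bound.

For the lower bound, suppose that $w=vx$ satisfies $|g_w|\ge2$, that is, $g_w\notin A\cup B$. Then $\eta(wg,x_vg_w)$ and $\eta(w,x_v)$ have disjoint supports, and each has squared norm at least $\frac12$. So each of the $N_j(g)$ such coordinates contributes at least $n$ to $\|F_j(xg)-F_j(x)\|^2$.
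\end{proof}

To finish, let $F_0(x)=\delta_x\in\ell_2(\G)$ and define
\[
F(x)\eqdef\bigoplus_{j=0}^\infty\frac{F_j(x)-F_j(1)}{j+1}.
\]
By Lemma~\ref{lem:level}, $F$ is well defined and Lipschitz. For $g\neq1$, the two lemmas give
\[
\|F(xg)-F(x)\|^2\ge2+\sum_{1\le j\le\log_2|g|}\frac{2^jN_j(g)}{(j+1)^2}\gtrsim\frac{|g|}{(\log(2|g|))^2}.
\]
Dividing $F$ by its Lipschitz constant proves Theorem~\ref{thm:precise}(ii).\qed

\section{Related work and open questions}\label{sec:history}

\subsection{Groups of intermediate growth}
The first groups with a compression exponent strictly between $0$ and $1$ were found in~\cite{AGS}. Bartholdi and Erschler~\cite{BE} constructed groups of intermediate growth whose embeddings into Hilbert space are arbitrarily badly distorted. For $\G$ itself, Smith~\cite{Smi} proved that the asymptotic dimension is infinite, using the fact that $\G$ is commensurable with its square.

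Commensurating actions of contracting branch groups were studied by Matte Bon, Nekrashevych and Zheng~\cite{MNZ}, who show that $\G$ has no metrically proper action on a CAT(0) cube complex. That result concerns counting measure. Theorem~\ref{thm:iso} applies to arbitrary invariant measures, for which proper actions do exist because $\G$ is amenable.

\subsection{The methods}
Lafforgue and Naor~\cite{LN} proposed to obstruct $L_1$ embeddings of Heisenberg groups by an isoperimetric inequality that compares translations in a distinguished direction with the perimeter. Naor and Young~\cite{NY} proved such an inequality. Our reduction to Theorem~\ref{thm:iso} is of the same kind, with the elements $\sigma^J(a)$ in the role of the center.

The square-root gain in Proposition~\ref{prop:step} resembles metric cotype~\cite{MN}: a generator moves many vertices of the tree by one step, whereas $\tau$ carries one subtree a long way. On a discrete torus one can move a single coordinate by a single step, and the proof in~\cite{CWX} takes place in that setting. We have no such moves, and the commuting elements $\kappa_t$ serve as a substitute. Linear interpolation along a line, as in Lemma~\ref{lem:level}, is a familiar way to embed groups of lamplighter type; compare~\cite{BZ}.

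\subsection{Questions}
Theorem~\ref{thm:precise} determines the exponent, but it leaves a factor of $e^{O((\log\log t)^2)}$ between its two bounds. We do not know the exact condition on $\omega$ under which an embedding into $L_1$ exists, or whether this condition is the same for $L_1$ and $L_2$. We also leave open the value of $\alpha_p(\G)$ for $p>2$. Finally, we do not know whether any group of intermediate growth admits a bi-Lipschitz embedding into $L_1$.

\end{document}
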